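\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cert}{\mathrm{Cert}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\KL}{\mathrm{KL}}

\begin{document}

\title{Approximation of Boolean Functions of Small Total Influence by Functions that Obey a Switching Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
H\aa stad's switching lemma says that a DNF of small width becomes very simple under a random restriction. It implies that narrow DNFs and small shallow circuits have a small total influence. Benjamini, Kalai and Schramm (1999) and Kahn and Kalai (2006) conjectured approximate converses to these facts. Both conjectures are false, and the junta and DNF approximation theorems that do hold lose an exponential.

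We prove a converse for the switching lemma itself, with a polynomial loss. Let $f$ be a Boolean function with mean $\mu$ and total influence at most $2K\mu$. We show that changing $f$ on a set of measure $\epsilon\mu$ yields a Boolean function $g$ with the following property, where $L=O((K/\epsilon)^7)$: for all $k\ge1$ and $p\le 1/L$, a $p$-random restriction of $g$ is both a DNF and a CNF of width less than $k$, except with probability $\mu(pLk)^k$. In particular, the Fourier spectrum and the sensitivity of $g$ have stretched-exponential tails.

For $k=1$ we obtain linear bounds. They characterize small total influence up to constant factors: a function is close to one of total influence $O(K)$ if and only if it is close to one that a random coalition of density $\Omega(1/K)$ is unlikely to be able to affect. We also show that the conjecture of Kahn and Kalai holds, with the width they proposed, once DNFs are replaced by a larger class that we call pseudo-DNFs.
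\end{abstract}

\section{Introduction}

\subsection{Background}

For $f\colon\{0,1\}^n\to\{0,1\}$, write $\mu(f)=\E[f]$ and let
\[
I(f)=\sum_{i=1}^n\Pr[f(x)\ne f(x\oplus e_i)]
\]
be the \emph{total influence} of $f$. Here $x$ is uniformly distributed. We say that $g$ \emph{$\eta$-approximates} $f$ if $\Pr[f\neq g]\le\eta$. With logarithms taken to base 2, the edge isoperimetric inequality on the cube reads
\begin{equation}\label{eq:iso}
I(f)\ge 2\mu(f)\log(1/\mu(f)).
\end{equation}

The standard source of functions with a small total influence is circuit complexity, and the standard way to analyze them is by random restrictions. Let $\R_p$ be the distribution of the random subcube $Q$ in which each coordinate, independently, is free with probability $p$ and is otherwise fixed to a uniform bit. Let $f_Q$ be the restriction of $f$ to $Q$, and let $\DT$ denote decision tree depth.

\begin{thm}[H\aa stad \cite{Has}; see {\cite[Section 4.4]{OD}}]\label{thm:hastad}
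If $f$ is a DNF of width at most $w$, then for all $p$ and $k$,
\[
\Pr_{Q\sim\R_p}[\DT(f_Q)\ge k]\le(5pw)^k.
\]
\end{thm}

For any $f$, the probability that $f_Q$ is non-constant is $pI(f)+O(p^2)$ as $p\to0$. So the bound $I(f)=O(w)$ is just the infinitesimal form of the case $k=1$ of Theorem~\ref{thm:hastad}. Linial, Mansour and Nisan \cite{LMN} and Boppana \cite{Bop} used the theorem to bound the total influence of circuits of small depth. Switching lemmas are known for other classes as well; see Rossman \cite{Ros}, who calls the best $\lambda$ in a bound of the form $(p\lambda)^k$ the \emph{criticality} of $f$. The one closest to our subject is due to Gopalan, Servedio, Tal and Wigderson \cite{GSTW}. It assumes that \emph{every} input has few sensitive coordinates, whereas $I(f)$ is only the average number of such coordinates.

\subsection{Inverse theorems for the total influence}

A basic problem in the analysis of Boolean functions is to go in the opposite direction, from a bound on $I(f)$ to structure. The classical result is Friedgut's junta theorem.

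\begin{thm}[Friedgut \cite{Fri}; see {\cite[Section 9.6]{OD}}]\label{thm:friedgut}
For $0<\eta\le1$, every Boolean function $f$ can be $\eta$-approximated by a Boolean function of $2^{O(I(f)/\eta)}$ coordinates.
\end{thm}

Two well-known conjectures sought to avoid the exponential loss by using a richer class than juntas. Benjamini, Kalai and Schramm \cite{BKS} conjectured an approximate converse to Boppana's bound. O'Donnell and Wimmer \cite{OW} refuted it, and Rossman, Servedio and Tan \cite{RST} found functions with $I(f)=O(\log n)$ that are far from all constant-depth circuits of quasipolynomial size. Kahn and Kalai \cite{KK} conjectured that a monotone function of mean $\mu$ for which \eqref{eq:iso} is tight up to a constant factor can be $\epsilon\mu$-approximated by a DNF of width $O(\log(1/\mu))$. Keller and Lifshitz refuted this, and determined what is true instead. (A version with a weaker bound was found independently by Keevash and Long \cite{KeLo}.)

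\begin{thm}[Keller and Lifshitz \cite{KL}]\label{thm:KL}
If $\mu(f)=\mu$ and $I(f)\le2\mu(\log(1/\mu)+M)$, then some DNF of width $\log(1/\mu)+2^{O(M/\epsilon)}$ is an $\epsilon\mu$-approximation of $f$. The exponential dependence on $M$ is necessary.
\end{thm}

For biased measures, Liu and Meng \cite{LM} recently proved Friedgut's conjecture on approximation by DNFs, and Filmus and Minzer \cite{FM} obtained the optimal width, which is again exponential. Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKLMS} showed that the Fourier spectrum of a balanced function of total influence $K$ is concentrated on $2^{O(K\log K)}$ characters.

The conclusions of these theorems are also satisfied by functions whose total influence is exponentially larger than assumed. Thus they do not characterize small total influence, even up to a polynomial.

\subsection{Our results}

We show that although a function of small total influence need not be close to a narrow DNF, it is always close to a function that responds to random restrictions much as a narrow DNF does. Let $\Cert(h)$ be the certificate complexity of $h$, that is, the least $k$ such that $h$ can be written both as a DNF and as a CNF of width at most $k$.

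\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $K\ge1$ and $0<\epsilon<1$, and put $L=C(K/\epsilon)^7$. Let $f\colon\{0,1\}^n\to\{0,1\}$ satisfy $\mu(f)=\mu$ and $I(f)\le2K\mu$. Then $f$ can be $\epsilon\mu$-approximated by a Boolean function $g$ such that
\[
\Pr_{Q\sim\R_p}[\Cert(g_Q)\ge k]\le\mu\,(pLk)^k
\]
for all integers $k\ge1$ and all $p\le1/L$.
\end{thm}

Taking $k=1$ and $p\to0$ gives $I(g)\le L\mu$, so the conclusion implies the hypothesis for $g$, up to a polynomial loss. In the setting of Kahn and Kalai, $L$ is polylogarithmic in $1/\mu$, whereas an approximating DNF may need width polynomial in $1/\mu$.

One function $g$ serves for all $k$. Hence a bound on a first moment is converted into strong tail bounds. Let $s(g,x)$ be the number of coordinates $i$ with $g(x)\neq g(x\oplus e_i)$.

\begin{cor}\label{cor:tails}
The function $g$ of Theorem~\ref{thm:main} satisfies, for every integer $k\ge1$:
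\begin{enumerate}
\item[(a)] $\Pr_{Q\sim\R_p}[\DT(g_Q)\ge k]\le2\mu\cdot2^{-k}$ whenever $p\le1/(20Lk^2)$;
\item[(b)] $\sum_{|R|\ge20Lk^3}\hat g(R)^2\le4\mu\cdot2^{-k}$;
\item[(c)] $\Pr_x[s(g,x)\ge2Lk^2]\le2\mu\cdot2^{-k}$.
\end{enumerate}
\end{cor}

For $k=1$ we lose only a constant factor. In the language of Ben-Or and Linial \cite{BL}, $g_Q$ is non-constant exactly when the coalition of free coordinates can choose the value of $g$ after seeing all the other bits.

\begin{thm}\label{thm:linear}
Let $\eta>0$.
\begin{enumerate}
\item[(a)] Every non-constant Boolean function $f$ can be $\eta$-approximated by a Boolean function $g$ such that
\[
\Pr_{Q\sim\R_p}[g_Q\mbox{ is non-constant}]\le2pI(f)\qquad\mbox{for all }p\le\min\{1/2,\eta/I(f)\}.
\]
\item[(b)] If $\Pr_{Q\sim\R_p}[g_Q\mbox{ is non-constant}]\le\eta$ for some $p\in(0,1)$, then $g$ can be $2\eta$-approximated by a Boolean function of total influence at most $4\eta/p$.
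\end{enumerate}
\end{thm}

So, up to absolute constant factors, being $\eta$-close to total influence $K$ is the same as being $\eta$-close to a function that a random coalition of density $\eta/K$ can affect with probability at most $\eta$.

Both theorems rest on the following relaxation of DNF width.

\begin{defn}\label{def:pseudo}
A Boolean function $g$ is a \emph{pseudo-DNF of width $w$} if every Boolean function $h\le g$ satisfies $I(g)-I(h)\le2w(\mu(g)-\mu(h))$.
\end{defn}

We will see that a subcube of co-dimension at most $w$ is a pseudo-DNF of width $w$, and that the class is closed under arbitrary ORs. In particular, it contains all DNFs of width $w$. For this class the conjecture of Kahn and Kalai (for the uniform measure) is true, with no monotonicity assumption, and the exponential in Theorem~\ref{thm:KL} disappears.

\begin{thm}\label{thm:pseudo}
Let $M,\epsilon>0$. If $\mu(f)=\mu>0$ and $I(f)\le2\mu(\log(1/\mu)+M)$, then $f$ can be $\epsilon\mu$-approximated by a pseudo-DNF $g\le f$ of width $w=\log(1/\mu)+M/\epsilon$. Moreover, for all $p<1$,
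\[
\Pr_{Q\sim\R_p}[g_Q\not\equiv0]\le(1-p)^{-w}\mu(g).
\]
\end{thm}

For comparison, if $g$ is a single subcube of co-dimension $w$, this probability equals $(1+p)^w\mu(g)$.

\medskip\noindent\textbf{Sharpness of the results.} One cannot take $g=f$ in these theorems. There are balanced functions with $I(f)<3$ whose restrictions typically have full certificate complexity as soon as $p\gg(\log n)/n$. The term $M/\epsilon$ in Theorem~\ref{thm:pseudo} is optimal up to a constant factor, and so is the bound $2pI(f)$ in Theorem~\ref{thm:linear}. We do not claim that Theorem~\ref{thm:main} is sharp. It falls short of H\aa stad's bound by the exponent 7 and by the factor $k$ in the base; see Section~\ref{sec:open}.

\medskip\noindent\textbf{Our techniques.} Fourier analysis enters the proof of Theorem~\ref{thm:main} only through Theorem~\ref{thm:friedgut}, which we use to bound $\log n$. The rest of the argument is geometric and combinatorial.

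We first replace $f$ by a minimizer of perimeter minus a multiple of volume, and prove that the random projections of a minimizer grow slowly. This is a discrete counterpart of Gromov's use of the Heintze--Karcher inequality for isoperimetric regions \cite{Gro}. Similar functionals are used in image denoising \cite{CE}. Next, we show that a minimizer rarely meets a random subcube in a set that is non-empty but very sparse. The proof is modelled on displacement convexity of entropy \cite{McC}; other forms of this principle on the cube appear in \cite{GRST,OV}. Finally, we prove a switching lemma for projections of dense sets. It combines Pajor's form of the Sauer--Shelah lemma \cite{Paj} with the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}, through the passage to a spread link that is familiar from the work of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}.

\medskip\noindent\textbf{Organization of the paper.} Section~\ref{sec:notation} fixes notation and outlines the argument. Section~\ref{sec:lemmas} contains the three ingredients described above, together with the proofs of Theorems~\ref{thm:linear} and~\ref{thm:pseudo}. Theorem~\ref{thm:main} and Corollary~\ref{cor:tails} are proved in Section~\ref{sec:proof}. Examples appear in Section~\ref{sec:examples} and open problems in Section~\ref{sec:open}.

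\section{Notations and Proof Overview}\label{sec:notation}

\subsection{Notations}

We identify a set $A\subseteq\{0,1\}^n$ with its indicator function, so that $\mu(A)$ is its density. A \emph{$p$-random set} contains each element of the ground set independently with probability $p$; we denote its law by $\nu_p$. For $S\subseteq[n]$, put
\[
\pi_SA=\{x:\mbox{ some }a\in A\mbox{ agrees with }x\mbox{ outside }S\}.
\]
This is the union of the translates $A\oplus v$ over all $v$ supported in $S$. The \emph{perimeter} of $A$ is
\[
b(A)=\tfrac12I(A)=\sum_{i=1}^n\big(\mu(\pi_{\{i\}}A)-\mu(A)\big),
\]
which is $2^{-n}$ times the number of edges leaving $A$. It is invariant under translation and complementation. Like every cut function, it is submodular: $b(A\cup B)+b(A\cap B)\le b(A)+b(B)$.

For $w\ge0$, let $F_w(A)=b(A)-w\mu(A)$. This function is submodular too. We write $\D_w$ for the class of pseudo-DNFs of width $w$. Thus
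\[
A\in\D_w\quad\Longleftrightarrow\quad F_w(A)\le F_w(B)\mbox{ for all }B\subseteq A.
\]
In particular, \emph{a set that minimizes $F_w$ among the subsets of a given set belongs to $\D_w$.}

Let
\[
V_A(p)=\Pr_{Q\sim\R_p}[Q\cap A\ne\emptyset]=\E_{S\sim\nu_p}[\mu(\pi_SA)].
\]
For any set function $\phi$, Russo's formula gives $\frac{d}{dp}\E[\phi(S)]=\frac1{1-p}\sum_i\E[\phi(S\cup\{i\})-\phi(S)]$. Therefore
\begin{equation}\label{eq:russo}
V_A'(p)=\frac1{1-p}\,\E_{S\sim\nu_p}[b(\pi_SA)].
\end{equation}
We will also use the elementary bounds
\begin{equation}\label{eq:elem}
(1-p)^{-w}\le4^{pw}\quad\mbox{if }p\le\tfrac12,\qquad\qquad4^{pw}\le1+2pw\quad\mbox{if }pw\le\tfrac12.
\end{equation}

A \emph{slice of order $j$} of a set $X\subseteq\{0,1\}^U$ is a set of the form $\{x_{U\setminus V}:x\in X,\ x_V=v\}$, where $|V|=j$ and $v\in\{0,1\}^V$. Its density is measured in $\{0,1\}^{U\setminus V}$. For $S\subseteq U$, the \emph{projection} of $X$ to $S$ is $X[S]=\{x_S:x\in X\}$, and $X$ \emph{shatters} $S$ if $X[S]=\{0,1\}^S$. Note that $\Cert(h)\ge k$ if and only if there is an input $y$ such that $h$ is non-constant on $\{x:x_V=y_V\}$ for every $V$ with $|V|<k$.

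Entropy and relative entropy, in bits, are denoted by $H$ and $\KL$. All constants implicit in $O(\cdot)$ are absolute.

\subsection{Proof overview}

The function $g$ of Theorem~\ref{thm:main} is the indicator of $\pi_JA$, where $A$ is a pseudo-DNF close to $f$ and $J$ is a sparse random set of coordinates. The analysis has three parts.

\begin{itemize}
\item \textbf{The set $\pi_JA$ is close to $A$.} The class $\D_w$ is closed under translations and unions, so it contains every $\pi_SA$. Hence $b(\pi_SA)\le w\mu(\pi_SA)$, and \eqref{eq:russo} becomes a differential inequality for $V_A$.

\item \textbf{Random subcubes meet $A$ densely or not at all.} The same argument, together with Hall's theorem, selects a point of $A$ from each subcube that meets $A$, without overloading any point. An entropy computation then shows that sparse non-empty intersections are exponentially rare.

\item \textbf{Projections of dense sets are simple.} Let $S$ be the set of free coordinates of a restriction, and let $X$ be the intersection of $A$ with the larger subcube in which $J\cup S$ is free. The restriction of $g$ is the projection $X[S\setminus J]$. Given the larger subcube, $S\setminus J$ is a sparse random subset of its free coordinates. If $X$ has no sparse slices of small order, such a projection has short certificates with high probability.
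\end{itemize}

\section{The Central Lemmas}\label{sec:lemmas}

\subsection{Projections of pseudo-DNFs grow slowly}

\begin{lem}\label{lem:closure}
The class $\D_w$ contains all subcubes of co-dimension at most $w$, and is closed under translations and unions. A slice of order $j$ of a member of $\D_w$ belongs to $\D_{w+j}$.
\end{lem}

\begin{proof}
If $A$ is a subcube of co-dimension $d$ and $B\subseteq A$, then $b(A)=d\mu(A)$ and $b(B)\ge d\mu(B)$. This gives the first assertion. Closure under translations is clear.

If $A\in\D_w$ and $B$ is any set, then by submodularity
\[
F_w(B\cup A)\le F_w(B)+F_w(A)-F_w(A\cap B)\le F_w(B).
\]
For $A,A'\in\D_w$ and $B\subseteq A\cup A'$, two applications give $F_w(A\cup A')\le F_w(B\cup A)\le F_w(B)$. Hence $A\cup A'\in\D_w$.

For the last assertion it suffices to treat $j=1$. Let $A'$ be the slice $x_1=c$ of $A\in\D_w$, and let $B'\subseteq A'$. Let $B\subseteq A$ be obtained by replacing this slice with $B'$ and keeping the other one. Since $\mu(\pi_{\{1\}}A)\ge\mu(\pi_{\{1\}}B)$,
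\[
w\mu(A\setminus B)\ge b(A)-b(B)\ge\tfrac12\big(b(A')-b(B')\big)-\mu(A\setminus B).
\]
As $\mu(A\setminus B)=\frac12\mu(A'\setminus B')$, we get $b(A')-b(B')\le(w+1)\mu(A'\setminus B')$.
\end{proof}

The next lemma shows that Definition~\ref{def:pseudo}, which refers only to edges, controls subcubes of every dimension. For a DNF, condition (iii) is the first step of Razborov's encoding proof of the switching lemma \cite{Raz}: one satisfies the first term that is still alive.

\begin{lem}\label{lem:growth}
For $A\subseteq\{0,1\}^n$ and $w>0$, the following are equivalent.
\begin{enumerate}
\item[(i)] $A\in\D_w$.
\item[(ii)] For all $p<1$ and $B\subseteq A$,
\[
\Pr_{Q\sim\R_p}[Q\mbox{ meets }A\mbox{ but not }B]\le(1-p)^{-w}\mu(A\setminus B).
\]
\item[(iii)] For every $p<1$ there is a randomized rule that assigns a point $a(Q)\in A\cap Q$ to each subcube $Q$ that meets $A$, such that for every $x$,
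\[
\Pr_{Q\sim\R_p}[Q\mbox{ meets }A\mbox{ and }a(Q)=x]\le(1-p)^{-w}2^{-n}.
\]
\end{enumerate}
When these conditions hold, we also have
\begin{equation}\label{eq:HK}
V_A(p)-\mu(A)\le\frac{b(A)}{w}\big((1-p)^{-w}-1\big).
\end{equation}
\end{lem}

\begin{proof}
Assume (i). By Lemma~\ref{lem:closure}, $\pi_SA\in\D_w$ for every $S$. If $B\subseteq A$ then $\pi_SB\subseteq\pi_SA$, and so
\[
b(\pi_SA)-b(\pi_SB)\le w\big(\mu(\pi_SA)-\mu(\pi_SB)\big).
\]
By \eqref{eq:russo}, the function $u=V_A-V_B$ satisfies $(1-p)u'\le wu$. Thus $(1-p)^wu(p)$ is non-increasing, which gives (ii).

In the same way, the inclusion $A\subseteq\pi_SA$ gives $b(\pi_SA)\le b(A)+w(\mu(\pi_SA)-\mu(A))$. So $u=V_A-\mu(A)+b(A)/w$ satisfies the same differential inequality, and \eqref{eq:HK} follows.

Assume (ii). Give each subcube $Q$ that meets $A$ the supply $\R_p(Q)$, and give each point of $A$ the capacity $(1-p)^{-w}2^{-n}$. Let $\mathcal W$ be a family of subcubes that meet $A$, and let $N=\bigcup_{Q\in\mathcal W}(A\cap Q)$. Every member of $\mathcal W$ misses $A\setminus N$, so $\R_p(\mathcal W)\le(1-p)^{-w}\mu(N)$. This is Hall's condition. By the max-flow min-cut theorem, the supply of each $Q$ can be distributed over $A\cap Q$ within the capacities, which gives (iii).

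Assume (iii). If $Q$ meets $A$ but not $B$, then $a(Q)\in A\setminus B$, so (ii) holds. Finally, (ii) is an equality at $p=0$, and comparing derivatives there gives (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
Let $A$ minimize $F_w$ among the subsets of $A_0=f^{-1}(1)$, so that $A\in\D_w$. Since $\mu(A)\le\mu$, inequality \eqref{eq:iso} gives $b(A)\ge\mu(A)\log(1/\mu)$. Hence
\[
-\frac M\epsilon\,\mu(A)\le F_w(A)\le F_w(A_0)\le\Big(M-\frac M\epsilon\Big)\mu,
\]
that is, $\mu(A)\ge(1-\epsilon)\mu$. The last assertion is Lemma~\ref{lem:growth}(ii) with $B=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
(a) Let $A_0=f^{-1}(1)$ and $w=b(A_0)/\eta$. Let $A$ minimize $b(A)+w\mu(A\triangle A_0)$ over all subsets of the cube, and let $g$ be its indicator. Comparison with $A_0$ gives $b(A)\le b(A_0)$ and $\mu(A\triangle A_0)\le\eta$. Comparison with an arbitrary set $B$ gives $b(A)-b(B)\le w\mu(A\triangle B)$, so both $A$ and its complement $A^c$ lie in $\D_w$. In the given range of $p$ we have $pw\le1/2$. By \eqref{eq:HK} and \eqref{eq:elem},
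\[
\Pr[g_Q\mbox{ is non-constant}]=V_A(p)+V_{A^c}(p)-1\le4p\,b(A)\le2pI(f).
\]

(b) Let $A=g^{-1}(1)$. Since $V_{A^c}(p)\ge1-\mu(A)$, the hypothesis gives $V_A(p)-V_A(0)\le\eta$. By the mean value theorem and \eqref{eq:russo}, there is $s\in(0,p)$ such that $\E[b(\pi_SA)]\le\eta/p$ for $S\sim\nu_s$. Also $\E[\mu(\pi_SA\setminus A)]\le\eta$. Hence some $S$ satisfies $p\,b(\pi_SA)+\mu(\pi_SA\setminus A)\le2\eta$, and $\pi_SA$ is the required approximation.
\end{proof}

\subsection{Sparse intersections with a random subcube are rare}

We need the fact that deleting half of the elements of a random set removes slightly more than half of its relative entropy. This is a strong data processing inequality in the sense of Ahlswede and G\'acs \cite{AG}. We include a proof in order to have an explicit constant.

\begin{lem}\label{lem:thin}
Let $0<p\le1/2$, let $S$ be any random subset of $[n]$, and let $S'$ be a uniformly random subset of $S$. Then
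\[
\KL(S'\,\|\,\nu_{p/2})\le\Big(\frac12-\frac p{16}\Big)\KL(S\,\|\,\nu_p).
\]
\end{lem}

\begin{proof}
We use natural logarithms in this proof. Let $d(r\|p)$ be the relative entropy between Bernoulli variables with means $r$ and $p$, and put $\psi(u,v)=u\ln(u/v)-u+v$. Then
\[
d(r\|p)=\psi(r,p)+\psi(1-r,1-p),\qquad d\big(\tfrac r2\big\|\tfrac p2\big)=\tfrac12\psi(r,p)+\tfrac12\psi(2-r,2-p).
\]
As functions of $r\in[0,1]$, both $\psi(1-r,1-p)$ and $\psi(2-r,2-p)$ vanish at $r=p$ together with their first derivatives. Their second derivatives are $1/(1-r)$ and $1/(2-r)$. It follows that
\[
\psi(2-r,2-p)\le\tfrac12\psi(1-r,1-p)\qquad\mbox{and}\qquad\psi(1-r,1-p)\ge\tfrac12(r-p)^2\ge\tfrac p4\,d(r\|p),
\]
where the last step uses $d(r\|p)\le(r-p)^2/(p(1-p))$. Therefore
\begin{equation}\label{eq:onebit}
d\big(\tfrac r2\big\|\tfrac p2\big)\le\tfrac12d(r\|p)-\tfrac14\psi(1-r,1-p)\le\big(\tfrac12-\tfrac p{16}\big)d(r\|p).
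\end{equation}

Now let $r_i=\Pr[i\in S\mid S\cap[i-1]]$. The chain rule gives $\KL(S\|\nu_p)=\sum_i\E[d(r_i\|p)]$. Given both $S\cap[i-1]$ and $S'\cap[i-1]$, the probability that $i\in S'$ is $r_i/2$. So the chain rule and convexity give $\KL(S'\|\nu_{p/2})\le\sum_i\E[d(\frac{r_i}2\|\frac p2)]$, and \eqref{eq:onebit} finishes the proof.
\end{proof}

\begin{lem}\label{lem:dense}
Let $A\in\D_w$ with $w>0$, and let $0<p\le1/2$. For every $t\ge0$,
\[
\Pr_{Q\sim\R_p}\big[\,0<|A\cap Q|\le2^{-t}|Q|\,\big]\le2^{-p(t-32w)/24}.
\]
\end{lem}

\begin{proof}
We may assume that the probability is positive; call it $2^{-\beta}$. From now on, let $Q$ be distributed as $\R_p$ conditioned on this event, so that $\KL(Q\|\R_p)=\beta$. Let $S$ be the set of free coordinates of $Q$.

By Lemma~\ref{lem:growth}(iii), there is a random point $a\in A\cap Q$ that takes each value with probability at most $2^\beta(1-p)^{-w}2^{-n}$. By \eqref{eq:elem},
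\begin{equation}\label{eq:alpha}
0\le\alpha:=n-H(a)\le\beta+2pw.
\end{equation}
Among all couplings of these two marginal laws under which $a\in Q$, choose one that maximizes $H(a\mid Q)$. Given $(a,Q)$, let $S'$ be a uniformly random subset of $S$, and let $Q'\subseteq Q$ be the subcube through $a$ with free set $S'$. We think of $Q'$ as the midpoint between $a$ and $Q$. Put
\[
\Delta=\E|S|-H(a\mid Q),\qquad\Delta'=\E|S'|-H(a\mid Q').
\]
Since $a\in A\cap Q$ and $|A\cap Q|\le2^{|S|-t}$, we have $\Delta\ge t$.

\medskip\noindent\emph{Step 1: $H(a\mid Q')\le H(a\mid Q',Q)$.} Draw $a^*$ from the conditional law of $a$ given $Q'$, independently of $(a,Q)$ given $Q'$. Then $a^*$ has the same law as $a$, and $a^*\in Q'\subseteq Q$. By the choice of the coupling, $H(a^*\mid Q)\le H(a\mid Q)$. The pairs $(a^*,Q')$ and $(a^*,S')$ determine each other, and so do $(a,Q')$ and $(a,S')$. Since $a$ and $S'$ are independent given $Q$,
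\[
H(a^*,Q'\mid Q)\le H(a^*\mid Q)+H(S'\mid Q)\le H(a\mid Q)+H(S'\mid Q)=H(a,Q'\mid Q).
\]
Subtracting $H(Q'\mid Q)$ gives $H(a^*\mid Q',Q)\le H(a\mid Q',Q)$. The left-hand side equals $H(a\mid Q')$.

\medskip\noindent\emph{Step 2: $\Delta'\ge\Delta/2$.} Condition on the values of $Q$ and $S'$. The law of $a$ does not depend on $S'$, and
\[
H(a_{S'}\mid a_{S\setminus S'})+H(a_{S\setminus S'}\mid a_{S'})\le H(a_S).
\]
Given $Q$, the sets $S'$ and $S\setminus S'$ have the same law. Averaging therefore gives $H(a\mid Q',Q)\le\frac12H(a\mid Q)$. Together with Step 1 and the equality $\E|S'|=\frac12\E|S|$, this proves $\Delta'\ge\Delta/2$.

\medskip\noindent\emph{Step 3: the chain rule.} Let $\Gamma$ be the average over $a$ of the relative entropy of the law of $S$ given $a$, with respect to $\nu_p$. Define $\Gamma'$ in the same way, using $S'$ and $\nu_{p/2}$.

Consider the relative entropy of $(a,S)$ with respect to a uniform point and an independent $p$-random set. Revealing $a$ first shows that it equals $\alpha+\Gamma$. Under the reference measure, $Q$ has law $\R_p$ and $a$ is uniform in $Q$. So revealing $Q$ first shows that it equals $\beta+\Delta$. The same reasoning applies to $(a,S')$, and we obtain
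\[
\alpha+\Gamma=\beta+\Delta,\qquad\alpha+\Gamma'=\KL(Q'\|\R_{p/2})+\Delta'\ge\Delta/2.
\]
Lemma~\ref{lem:thin}, applied for each value of $a$, gives $\Gamma'\le(\frac12-\frac p{16})\Gamma$. Hence
\[
\frac\Delta2\le\alpha+\Big(\frac12-\frac p{16}\Big)(\beta+\Delta).
\]
Using \eqref{eq:alpha}, we conclude that $pt/16\le p\Delta/16\le\alpha+\beta/2\le3\beta/2+2pw$. Thus $\beta\ge p(t-32w)/24$.
\end{proof}

\subsection{A switching lemma for projections}

We use two known results.

\begin{thm}[Pajor \cite{Paj}]\label{thm:pajor}
Every $X\subseteq\{0,1\}^U$ shatters at least $|X|$ subsets of $U$.
\end{thm}

A random set $S$ is \emph{$\theta$-spread} if $\Pr[T\subseteq S]\le\theta^{|T|}$ for all $T$. For a non-trivial increasing family $\mathcal U$, let $p_c(\mathcal U)$ be the value of $p$ for which $\nu_p(\mathcal U)=1/2$.

\begin{thm}[Frankston, Kahn, Narayanan and Park \cite{FKNP}]\label{thm:FKNP}
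There is an absolute constant $C_0$ with the following property. If a non-trivial increasing family $\mathcal U$ on at most $n$ elements contains the support of a $\theta$-spread random set, then $p_c(\mathcal U)\le C_0\theta\log(2n)$.
\end{thm}

This is \cite[Theorem 1.1]{FKNP}, since the fractional expectation-threshold of such a family is at most $\theta$.

\begin{lem}\label{lem:proj}
Let $X\subseteq\{0,1\}^U$ with $|U|\le n$, let $k\ge1$ be an integer, and let $\Lambda\ge1$. Suppose that every non-empty slice of $X$ of order less than $k$ has density at least $2^{-\Lambda}$. Then a $\gamma$-random set $S\subseteq U$ satisfies
\[
\Pr\big[\Cert(X[S])\ge k\big]\le\big(8C_0\gamma\Lambda\log(2n)\big)^k.
\]
\end{lem}

\begin{proof}
Call $S$ \emph{bad} if $\Cert(X[S])\ge k$, and let $\delta$ be the probability of this event. Put $\theta=1/(8C_0\Lambda\log(2n))$, and suppose for a contradiction that $\delta>(\gamma/\theta)^k$. In particular, $\gamma<\theta$.

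For each bad $S$, fix an input $y(S)\in\{0,1\}^S$ at which $X[S]$ has no certificate of size less than $k$. For $V\subseteq U$ and $v\in\{0,1\}^V$, let
\[
m(V,v)=\Pr\big[V\subseteq S\mbox{ and }y(S)_V=v\ \big|\ S\mbox{ is bad}\big]\le\gamma^{|V|}/\delta.
\]
Choose a pair $(V,v)$ with $m(V,v)\ge\theta^{|V|}$ and with $|V|$ as large as possible. (The empty pair satisfies the inequality.) Then $\delta\le(\gamma/\theta)^{|V|}$, so $|V|<k$.

Now condition on the event that $S$ is bad, $V\subseteq S$ and $y(S)_V=v$. For non-empty $T\subseteq U\setminus V$, the maximality of $|V|$ shows that the conditional probability of $T\subseteq S$ is
\[
\sum_{u\in\{0,1\}^T}\frac{m(V\cup T,(v,u))}{m(V,v)}\le(2\theta)^{|T|}.
\]
So $S\setminus V$ is $2\theta$-spread.

Let $X'$ be the slice $x_V=v$ of $X$, and let $\mathcal U$ be the increasing family of subsets of $U\setminus V$ that $X'$ does not shatter. For every $S$ in the conditioning event, $X[S]$ is non-constant on $\{x:x_V=v\}$, because $|V|<k$. This says that $X'\ne\emptyset$ and $S\setminus V\in\mathcal U$. In particular $\mathcal U$ is non-trivial, and Theorem~\ref{thm:FKNP} gives
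\[
p_c(\mathcal U)\le2C_0\theta\log(2n)=\frac1{4\Lambda}.
\]

On the other hand, $X'$ has density at least $2^{-\Lambda}$. By Theorem~\ref{thm:pajor}, the decreasing family $\mathcal U^c$ satisfies $\nu_{1/2}(\mathcal U^c)\ge2^{-\Lambda}$. Let $r=\lfloor\Lambda\rfloor+1\le2\Lambda$. The union of $r$ independent $\frac1{2r}$-random sets is a $q$-random set with $q\le1/2$, and if the union lies in $\mathcal U^c$ then so do all $r$ sets. Hence $\nu_{1/(2r)}(\mathcal U^c)\ge2^{-\Lambda/r}>1/2$. Thus $p_c(\mathcal U)>1/(2r)\ge1/(4\Lambda)$, a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Let $f,\mu,K,\epsilon$ be as in Theorem~\ref{thm:main}. We may assume $\mu>0$. Set
\[
w=6K/\epsilon,\qquad p_0=\frac{\epsilon}{24w}.
\]
By \eqref{eq:iso}, we have $\log(1/\mu)\le K\le w$.

\medskip\noindent\textbf{Reducing the dimension.} Apply Theorem~\ref{thm:friedgut} with $\eta=\epsilon\mu/9$. It gives a function $f^\circ$ that $\eta$-approximates $f$ and depends only on a set $T$ of $2^{O(w)}$ coordinates, which we may take to be non-empty. For a uniform assignment $y$ to the other coordinates, let $f_y(x)=f(x_T,y)$. Then $\E[I(f_y)]\le2K\mu$ and $\E_y\Pr_x[f_y\ne f^\circ]\le\eta$. So for some $y$ we have both $I(f_y)\le4K\mu$ and $\Pr[f_y\ne f^\circ]\le2\eta$. This $f_y$ is an $\epsilon\mu/3$-approximation of $f$.

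From now on we work in $\{0,1\}^T$ and write $n=|T|$, so that
\[
\log(2n+1)=O(w).
\]
The discarded coordinates will be irrelevant to $g$, and so do not affect $\Cert(g_Q)$. The set $A_0=f_y^{-1}(1)$ satisfies $b(A_0)\le2K\mu$ and $\mu(A_0)\le4\mu/3$.

\medskip\noindent\textbf{The construction.} Let $A$ minimize $F_w$ among the subsets of $A_0$. Then $A\in\D_w$, and $F_w(A)\le F_w(A_0)$ gives
\[
\mu(A_0\setminus A)\le b(A_0)/w\le\epsilon\mu/3.
\]
Let $J$ be a $p_0$-random set, and let $g^J$ be the indicator of $\pi_JA$. By Lemma~\ref{lem:growth}(ii) and \eqref{eq:elem},
\[
\E_J[\mu(\pi_JA\setminus A)]\le2p_0w\,\mu(A)\le\epsilon\mu/9.
\]
By Markov's inequality, $\mu(\pi_JA\setminus A)\le\epsilon\mu/3$ with probability at least $2/3$. Adding the three errors, we get
\begin{equation}\label{eq:close}
\Pr_J\big[g^J\mbox{ is an }\epsilon\mu\mbox{-approximation of }f\big]\ge2/3.
\end{equation}
Write $P_J(p,k)=\Pr_{Q\sim\R_p}[\Cert(g^J_Q)\ge k]$.

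\begin{claim}\label{claim:avg}
There is $L_0=O(w^4/\epsilon^2)$ such that $\E_J[P_J(p,k)]\le\mu(pL_0k)^k$ for all $k\ge1$ and $p\le p_0$.
\end{claim}

\begin{proof}
Generate $Q\sim\R_p$ as the subcube through a uniform point $z$ with a $p$-random free set $S$. Let $U=J\cup S$, and let $Q^+$ be the subcube through $z$ with free set $U$. Then $Q^+$ has law $\R_q$, where $q=p_0+p-p_0p\in[p_0,2p_0]$. Regard $X=A\cap Q^+$ as a subset of $\{0,1\}^U$.

For $x\in Q$, we have $g^J(x)=1$ if and only if some point of $A$ agrees with $z$ outside $U$ and with $x$ on $U\setminus J$. Therefore
\[
\Cert(g^J_Q)=\Cert(X[U\setminus J]).
\]
Given $Q^+$, the set $U\setminus J$ is a $\gamma$-random subset of $U$, where $\gamma=p(1-p_0)/q\le p/p_0$.

Let $\Lambda=\Lambda(Q^+)\ge1$ be the least number such that all non-empty slices of $X$ of order less than $k$ have density at least $2^{-\Lambda}$. If $X=\emptyset$ then $g^J_Q$ is constant. So Lemma~\ref{lem:proj}, applied for each value of $Q^+$, gives
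\begin{equation}\label{eq:moment}
\E_J[P_J(p,k)]\le\Big(\frac{8C_0p\log(2n)}{p_0}\Big)^k\,\E\big[\mathbf 1_{X\ne\emptyset}\,\Lambda^k\big].
\end{equation}

It remains to bound the last expectation. By Lemma~\ref{lem:growth}(ii) and \eqref{eq:elem},
\[
\Pr[X\ne\emptyset]\le(1+4p_0w)\mu(A)\le2\mu.
\]
There are at most $(2n+1)^k$ pairs $(V,v)$ with $V\subseteq[n]$, $|V|<k$ and $v\in\{0,1\}^V$. Fix such a pair, and let $A'$ be the slice $x_V=v$ of $A$. By Lemma~\ref{lem:closure}, $A'\in\D_{w+k}$. If $V\subseteq U$, then the slice $x_V=v$ of $X$ is the intersection of $A'$ with the subcube of $\{0,1\}^{[n]\setminus V}$ determined by $Q^+$. Without any conditioning, that subcube has law $\R_q$. By Lemma~\ref{lem:dense} and a union bound, for $t>1$,
\[
\Pr[\Lambda\ge t]\le(2n+1)^k\,2^{-q(t-32(w+k))/24}.
\]
Put
\[
t_0=32(w+k)+\frac{24}{p_0}\big(k\log(2n+1)+\log(1/\mu)\big)=O(kw/p_0).
\]
Then $\Pr[\Lambda\ge t_0+u]\le\mu\,2^{-p_0u/24}$ for all $u\ge0$, and integration gives $\E[(\Lambda-t_0)_+^k]\le\mu(35k/p_0)^k$. Consequently,
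\[
\E\big[\mathbf 1_{X\ne\emptyset}\,\Lambda^k\big]\le2^k\big(2\mu t_0^k+\mu(35k/p_0)^k\big)\le\mu\big(O(kw/p_0)\big)^k.
\]
Substituting into \eqref{eq:moment} proves the claim, with $L_0=O(w^2/p_0^2)=O(w^4/\epsilon^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We must find one set $J$ that works for all $p$ and $k$. Let $m=\lceil\log(2n)\rceil$ and $p_j=2^{-j}p_0$ for $0\le j\le m$. By Claim~\ref{claim:avg}, the random variable
\[
Z=\sum_{j=0}^m\sum_{k\ge1}\frac{P_J(p_j,k)}{\mu(2p_jL_0k)^k}
\]
has expectation at most $m+1$. By \eqref{eq:close} and Markov's inequality, there is a set $J$ such that $Z\le3(m+1)$ and $g=g^J$ is an $\epsilon\mu$-approximation of $f$. For this $J$,
\[
P_J(p_j,k)\le3(m+1)\,\mu(2p_jL_0k)^k\qquad\mbox{for all }j,k.
\]

Restricting a function further cannot increase its certificate complexity, so $P_J(p,k)$ is non-decreasing in $p$. For $p_m\le p\le p_0$, it follows that $P_J(p,k)\le3(m+1)\mu(4pL_0k)^k$.

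For $p<p_m$, write $P_J(p,k)=\sum_{|S|\ge k}c_S\,p^{|S|}(1-p)^{n-|S|}$, where the coefficients $c_S\ge0$ do not depend on $p$. Since $(1-p_m)^n\ge1/2$,
\[
P_J(p,k)\le2(p/p_m)^kP_J(p_m,k)\le6(m+1)\,\mu(2pL_0k)^k.
\]

The theorem therefore holds for every $L\ge\max\{1/p_0,\,12(m+1)L_0\}$. This maximum is $O(w^5/\epsilon^2)=O(K^5/\epsilon^7)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tails}]
(a) Perform the restriction in two stages, with parameters $p'=1/(2Lk)$ and $p''=p/p'\le1/(10k)$. By Theorem~\ref{thm:main}, after the first stage the certificate complexity is at least $k$ with probability at most $\mu2^{-k}$, and the function is non-constant with probability at most $\mu$. A function of certificate complexity less than $k$ is a DNF of width less than $k$. By Theorem~\ref{thm:hastad}, the second stage leaves it with decision tree depth at least $k$ with probability at most $2^{-k}$. Adding the two contributions gives (a).

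(b) This is the argument of \cite{LMN}. Let $p=1/(20Lk^2)$, and let $S$ be the free set of $Q\sim\R_p$. The expected Fourier weight of $g_Q$ on the levels $k$ and above equals $\sum_R\hat g(R)^2\Pr[|R\cap S|\ge k]$; see \cite[Section 4.3]{OD}. It is at most $\Pr[\DT(g_Q)\ge k]$, since degree is at most decision tree depth. A binomial variable with mean at least $k$ is at least $k$ with probability at least $1/2$. So (b) follows from (a).

(c) Let $p=1/(2Lk)$, and let $Q$ be the subcube through $x$ with a $p$-random free set. If $s(g,x)\ge2Lk^2$, then with probability at least $1/2$ there are $k$ or more free sensitive coordinates. In that case $\Cert(g_Q)\ge k$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{Sharpness Examples}\label{sec:examples}

Our first example shows that the original function may fail to simplify at all.

\begin{prop}
For $n=2^r-1$ with $r\ge2$, there is a balanced function $f$ of $n+1$ variables with $I(f)<3$ and with the following property. For $Q\sim\R_p$, with probability at least $1-n(1-p)^{n/2}$, the certificate complexity of $f_Q$ equals the dimension of $Q$.
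\end{prop}

\begin{proof}
Let $h$ be the indicator of the Hamming code in $\{0,1\}^n$, and let $f(x_0,x)=x_0\oplus h(x)$. Then $I(f)=1+2n/(n+1)$. The columns of the parity check matrix are the non-zero vectors of $\mathbb F_2^r$, and each of the $n$ hyperplanes of $\mathbb F_2^r$ misses $(n+1)/2$ of them. So with the stated probability, the columns indexed by the free coordinates span $\mathbb F_2^r$. In that case $Q$ contains a point $(x_0,x)$ with $x$ a codeword. All coordinates are sensitive at such a point.
\end{proof}

Next, let $f$ be the parity of $K$ bits. Every $g$ that $\frac14$-approximates $f$ has $I(g)\ge K/2$. Letting $p\to0$, we see that the bound in Theorem~\ref{thm:linear}(a) is optimal up to a constant factor, and that $L$ must be $\Omega(K)$ in Theorem~\ref{thm:main}.

Placing a parity inside a small subcube shows that the dependence on $\epsilon$ in Theorem~\ref{thm:pseudo} is also correct.

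\begin{prop}
Let $j\ge1$, $N\ge8(j+1)$ and $\epsilon=2^{-j-3}$. Let
\[
f(x_0,y,z)=x_0\oplus\big(y_1\wedge\dots\wedge y_j\wedge(z_1\oplus\dots\oplus z_N)\big),
\]
so that $\mu=\mu(f)=1/2$, and define $M$ by $I(f)=2\mu(\log(1/\mu)+M)$. If a pseudo-DNF of width $w$ is an $\epsilon\mu$-approximation of $f$, then $w\ge M/(64\epsilon)$.
\end{prop}

\begin{proof}
A direct computation gives $M=2^{-j}(N+j)\le16\epsilon N$. Let $A'$ be the slice $x_0=0$, $y=(1,\dots,1)$ of the pseudo-DNF. It differs from the parity of $z$ on at most $1/8$ of the points, so $b(A')\ge3N/8$. By Lemma~\ref{lem:closure}, $A'\in\D_{w+j+1}$, and hence $b(A')\le w+j+1$. Thus $w\ge N/4\ge M/(64\epsilon)$.
\end{proof}

\section{Open Problems}\label{sec:open}

\noindent\textbf{The exact form of H\aa stad's bound.} We expect that the linear dependence in Theorem~\ref{thm:linear} extends to all $k$. This would mean that, up to small changes of the function, total influence and criticality are the same parameter.

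\begin{conjecture}
Every Boolean function $f$ with $I(f)\le K$, where $K\ge1$, can be $\epsilon$-approximated by a Boolean function $g$ such that $\Pr_{Q\sim\R_p}[\DT(g_Q)\ge k]\le(O_\epsilon(pK))^k$ for all $p$ and $k$.
\end{conjecture}

We cannot prove this even with a polynomial in $K$ in place of $K$. In our argument the extra factor $k$ comes from the $k$'th moment of $\Lambda$ in \eqref{eq:moment}.

\medskip\noindent\textbf{Circuits of slowly growing depth.} The examples of \cite{RST} rule out approximation of functions of total influence $K$ by circuits of size $2^{\mathrm{poly}(K)}$ and constant depth. Does depth $\mathrm{polylog}(K)$ suffice? By Theorem~\ref{thm:main}, it is enough to answer this for functions that obey a switching lemma.

\medskip\noindent\textbf{Biased measures.} Kahn and Kalai stated their conjectures for all biased measures on the cube. It would be interesting to have a version of Theorem~\ref{thm:main} in which $L$ is polynomial in the normalized total influence and does not depend on the bias. Our proof uses the junta theorem to bound $\log n$, and this step is not available when the bias is small.

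\end{document}
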